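\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Id}{\mathrm I_d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\T}{\mathsf T}
\newcommand{\an}{\mathsf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1 --}}
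\allowdisplaybreaks

\begin{document}
\title{The sharp threshold of degree-four sum-of-squares\\ for fitting two hyperplanes to random points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ellipsoid fitting is the degree-two sum-of-squares relaxation of the question whether $n$ random points of $\R^d$ lie on two parallel hyperplanes $\ip xv=\pm1$. Its threshold $d^2/4$ was recently established. We determine the threshold of the next level of the hierarchy. For uniform points on the sphere, the degree-four relaxation is feasible with high probability if $n\le(\alpha_\star-\varepsilon)d^2$ and infeasible if $n\ge(\alpha_\star+\varepsilon)d^2$. The constant $\alpha_\star\approx0.0795$ solves an explicit equation involving the semicircle law. It is also the threshold for certifying that Gaussian points admit no approximate fit. The proof solves the semidefinite program and its dual in a limiting algebra of tensor networks, and transfers both solutions to finite dimension in operator norm.
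\end{abstract}

\section{Introduction}

Let $x_1,\dots,x_n$ be independent $\mathcal N(0,\Id/d)$ vectors and let $\omega_i=x_i/\|x_i\|$. The \emph{planted affine planes} problem \cite{GJJPR} asks for a certificate that random points do not lie on a pair of parallel hyperplanes. For the points $\omega_i$, this means refuting the system
\begin{equation}\label{eq:system}
\ip{\omega_i}v^2=1\qquad(i\in[n]).
\end{equation}
Almost surely there is no solution once $n>d$, but the sum-of-squares hierarchy needs many more points to detect this. Its first level replaces $vv^\T$ by a positive semidefinite matrix, which gives the ellipsoid fitting problem. For the points $x_i$ that problem is feasible when $n\le d^2/C$ \cite{BMMP,HKPX,TW}, and its threshold is now known to be $d^2/4$ \cite{MW,CPTX,KS}. For the points $\omega_i$ it is always feasible, since the sphere fits.

We consider the next level. A \emph{degree-four pseudo-expectation} is a linear functional $\pE$ on polynomials in $v$ of degree at most four, with $\pE1=1$ and $\pE p^2\ge0$ whenever $\deg p\le2$. It \emph{satisfies} a quadratic equation $f=0$ if $\pE[fp]=0$ whenever $\deg p\le2$. Let $\sigma$ have the semicircle law on $[-2,2]$, and for $0<\beta<1$ put
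\begin{equation}\label{eq:theta}
\theta(\beta)=(1-\beta)^2\Big(1-\min_{\tau\in\R}\Big\{\frac{\beta^2\tau^2}{1-\beta^2}+\E(\sigma-\tau)_+^2\Big\}\Big).
\end{equation}
This function is continuous and decreases strictly from $1$ to $0$. Define $\alpha_\star$ by
\[
\theta(2\alpha_\star)=\tfrac23 .
\]
Numerically, $\alpha_\star\approx0.0795$.

\begin{theorem}[The degree-four threshold]\label{thm:main}
Let $d\to\infty$.
\begin{itemize}
\item[(i)] If $\limsup n/d^2<\alpha_\star$, then with high probability some degree-four pseudo-expectation satisfies all the equations \eqref{eq:system}, together with $\|v\|^2=d$.
\item[(ii)] If $\liminf n/d^2>\alpha_\star$, there is $c>0$ such that with high probability every degree-four pseudo-expectation obeys
\[
\pE\sum_{i=1}^n\big(\ip{y_i}v^2-1\big)^2\ge c\,d^2,
\]
both for $y_i=\omega_i$ and for $y_i=x_i$. In particular, none satisfies \eqref{eq:system}.
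\end{itemize}
\end{theorem}

\head{Scope}
For the unnormalized points $x_i$, the theorem gives the sharp threshold for approximate fitting (Corollary~\ref{cor:dual}). It also shows that degree four refutes the exact equations above $\alpha_\star d^2$, less than a third of what degree two requires. We do not determine the threshold for the exact equations $\ip{x_i}v^2=1$, which may be smaller because the norms fluctuate. In part (i) we do not impose the hypercube constraints used in \cite{GJJPR}.

\subsection{Motivation and related literature}

\head{Degree two}
The ellipsoid fitting conjecture goes back to Saunderson, Chandrasekaran, Parrilo and Willsky \cite{SCPW}. Bandeira, Maillard, Mendelson and Paquette \cite{BMMP} obtained the right order of magnitude from a bound on the Gram matrix of the $\omega_i\omega_i^\T$. The sharp constant was proved independently by Misiakiewicz and Wen \cite{MW}, by de la Cerda, Potechin, Tulsiani and Xu \cite{CPTX}, and by Koehler and Sohn \cite{KS}.

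\head{Higher degrees}
Planted affine planes underlies sum-of-squares lower bounds for the Sherrington--Kirkpatrick model \cite{MRX,GJJPR}. The lower bound stated in \cite{GJJPR} covers high degrees, for $n\le d^{3/2-\varepsilon}$. For polynomial systems with independent coefficients, Hsieh and Kothari \cite{HK} give refutations at every degree, with evidence of optimality up to constant factors. Potechin and Xu \cite{PX} determined the Lov\'asz number of $G(n,1/2)$, another degree-two quantity, and describe it as a prerequisite for sharp transitions at higher degrees. To our knowledge, Theorem~\ref{thm:main} is the first such transition for planted affine planes.

\head{Comparison with recent work}
As in \cite{PX,CPTX}, our solution is a nonnegative function of a semicircular matrix that is defined self-consistently, and Chebyshev polynomials appear as concatenations of diagrams. At degree four there are two further difficulties. The unknown is a symmetric $4$-tensor, so it must coincide with its other flattenings. This deterministic constraint removes two thirds of the dimensions, which is the origin of the $2/3$ above. Moreover, the equations form a rank-deficient linear system in about $d^4/24$ unknowns, which has to be solved exactly with control of an operator norm.

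Several tools are adapted from other work. Our cut bound is a version of the graph matrix bounds of \cite{AMP}. Creation and annihilation operators are used to bound random matrix norms in \cite{BKNPW,Shl}. Freeness between different flattenings goes back to \cite{MP}, and \eqref{eq:haagerup} below is an inequality of Haagerup type \cite{Haa}. Section~\ref{sec:tail} uses the polynomial method of \cite{CGTV}. We prove the versions that we need.

\subsection{The dual semidefinite program}

\begin{corollary}[Dual problem]\label{cor:dual}
Suppose $n/d^2\to\alpha\in(0,\infty)$. Let $\Gamma$ be the supremum of the numbers $\gamma$ for which
\[
\frac1n\sum_{i=1}^n\big(\ip{x_i}v^2-1\big)^2-\gamma
\]
is a sum of squares of polynomials in $v$. If $\alpha<\alpha_\star$, then $\Gamma=O(1/d)$ in probability. If $\alpha>\alpha_\star$, then $\Gamma\ge c(\alpha)>0$ with high probability.
\end{corollary}

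\begin{proof}
The functional of Theorem~\ref{thm:main}(i) has $\pE(\ip{x_i}v^2-1)^2=(\|x_i\|^2-1)^2$, whose mean is $2/d$. The second claim follows from Theorem~\ref{thm:main}(ii) by separation, since the cone of sums of squares of quadratics is closed.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\head{Notation}
Let $E$ be the space of symmetric $d\times d$ matrices, $E_0$ its traceless subspace, and $P_0=1-\Id\Id^\T/d$ the projection onto $E_0$. The four index positions of a tensor $A_{abce}$ are its \emph{legs} $1,2,3,4$. We read $A$ as a matrix with rows $(a,b)$ and columns $(c,e)$. A statement ``on $E_0$'' concerns $P_0AP_0$. Let $\Pi$ be symmetrization over the legs, and let $\Theta$ be the orthogonal projection onto symmetric tensors with vanishing traces. For symmetric $A$,
\begin{equation}\label{eq:harm}
\Theta A=A-\frac1{d+4}\sum\delta\otimes\Tr A+\frac{\Tr\Tr A}{(d+2)(d+4)}\sum\delta\otimes\delta .
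\end{equation}
Here $\Tr$ contracts two legs, and the sums run over the six and the three placements of the Kronecker symbols. The map $\Theta$ kills every tensor in which a factor $\delta$ joins two legs. Put $g_i=P_0(x_ix_i^\T)$, let $G:\R^n\to E_0$ have columns $g_i$, and let $L$ be its range. Constants may depend on $\alpha$.

Let $\cF$ be the space of polynomials in the $x_{ia}$ with the $L^2$ norm. A random matrix $A$ with polynomial entries acts by multiplication on vectors with entries in $\cF$. For this or any other operator on such vectors, $\|A\|_M$ is its norm on inputs of degree at most $M$. We write $A\equiv A'$, and call $A-A'$ \emph{negligible}, if $\|A-A'\|_M\le d^{-1/2+o(1)}$ whenever $M$ is at most a fixed power of $\log d$. If $A$ has $d^{O(1)}$ entries, each of degree at most $\log d$, then
\begin{equation}\label{eq:fact}
\|A\|_\op\le(1+o(1))\|A\|_{\log^4d}\quad\text{with high probability.}
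\end{equation}
Indeed, for $m=\lfloor\log^2d\rfloor$ we have $\E\|(A^\T A)^m\|_F^2\le d^{O(1)}\|A\|_{\log^4d}^{4m}$, and Markov's inequality applies.

\subsection{Reducing to two matrix problems}

We first check that $\alpha_\star<1/12$. At $\tau=\sqrt2$ one has $\E(\sigma-\tau)_+^2=\frac34-\frac7{3\pi}$ and $\E(\sigma-\tau)_+=\sqrt2(\frac5{6\pi}-\frac14)$. Bounding the convex function $\E(\sigma-\tau)_+^2$ by its tangent there shows that, for $\beta=1/6$, the minimum in \eqref{eq:theta} exceeds $0.05$. Hence $\theta(1/6)<2/3$.

By adding or deleting points, we may therefore assume from now on that
\[
n=\lceil\alpha d^2\rceil,\qquad\alpha\text{ is rational},\qquad\beta:=2\alpha<1/6 .
\]

\begin{proposition}\label{prop:main}
The following hold with high probability.
\begin{itemize}
\item[(i)] If $\theta(\beta)>2/3$, there is $T=\Theta T$ with $(1+T)G=0$ and $1+T\succeq0$ on $E_0$.
\item[(ii)] If $\theta(\beta)<2/3$, there is a symmetric matrix $Y$ on $E$ with $\Pi Y=0$ and $\|Y\|_\op\le d^{o(1)}$, such that $Y\preceq-c+CGG^\T$ on $E_0$.
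\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), let the odd moments vanish and put
\[
\pE vv^\T=\Id,\qquad\pE v^{\otimes4}=\frac d{d+2}\big(2\cdot1+\Id\Id^\T+2T\big).
\]
The last tensor is symmetric. As a matrix on $E$ it is positive semidefinite, kills each $g_i$, and maps $\Id$ to $d\,\Id$. The last property says that $\pE$ satisfies $\|v\|^2=d$. Thus the constant term of a quadratic $p$ can be replaced by a multiple of $\|v\|^2$, which gives $\pE p^2\ge0$. Finally, $\ip{g_i}{vv^\T}=\|x_i\|^2(\ip{\omega_i}v^2-\|v\|^2/d)$, so $\pE$ satisfies \eqref{eq:system}.

For (ii), the matrix $\Sigma=\pE v^{\otimes4}$ is positive semidefinite with trace $m=\pE\|v\|^4$, and $\ip\Sigma Y=0$. Its quadratic form at the unit vector $\Id/\sqrt d$ equals $m/d$. By Cauchy--Schwarz, $\ip\Sigma{P_0YP_0}=o(m)$. Hence
\begin{equation}\label{eq:homog}
\pE\sum_i\ip{g_i}{vv^\T}^2\ge c\,m .
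\end{equation}
Put $f_i=\ip{y_i}v^2-1$, let $\bar f$ be their average, and let $A=\frac dn\sum_iy_iy_i^\T$. With high probability $\|A-\Id\|_\op=o(1)$ and $\|x_i\|=1+o(1)$ uniformly in $i$. We have
\[
\ip{g_i}{vv^\T}=\frac{\|x_i\|^2}{\|y_i\|^2}\Big(f_i-\bar f+\frac1d\,v^\T\big(A-\|y_i\|^2\Id\big)v\Big).
\]
Since $\pE(v^\T A'v)^2\le\|A'\|_\op^2\,m$ for every symmetric $A'$, inequality \eqref{eq:homog} gives $m\le C\,\pE\sum_if_i^2$. The identity $1=v^\T Av/d-\bar f$ then gives $1\le Cm/d^2+2\pE\bar f^2\le Cd^{-2}\,\pE\sum_if_i^2$.
\end{proof}

\subsection{An algebra of words}

We build a Euclidean space that describes the relevant tensors as $d\to\infty$. Let $\cM=\bigoplus_{k\ge0}\cL^{\otimes k}$ be the tensor algebra over a space of \emph{letters} $\cL=\R W\oplus\cX$. We write $\circ$ for concatenation, $1$ for the empty word, and $|\cdot|$ for the norm. The letter $W$ is orthogonal to $\cX$, has $|W|^2=\beta$, and has \emph{size} one. Sizes add under concatenation. Let $\cB$ consist of the combinations of words of length at least two that are invariant under reversal. The space $\cX$ is a copy of $\cB$:
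\[
\cX=\{RB:B\in\cB\},\qquad|RB|^2=2|B|^2,
\]
where $R$ is linear and preserves size. A word of length at least two is larger than each of its letters, so this defines $\cM$ by induction on the size. The part of size $s$ has dimension at most $C^s$.

For a letter $X$, put $\ell_XA=X\circ A$. Let $\Lambda$ be the projection onto words that begin with $W$. Then
\begin{equation}\label{eq:relations}
\ell_X^*\ell_{X'}=\ip X{X'},\qquad\Lambda=\Lambda^*=\Lambda^2,\qquad\Lambda\ell_W=\ell_W,\qquad\Lambda\ell_X=0\quad(X\in\cX).
\end{equation}
To a word $w=X_1\circ\dots\circ X_k$, with each $X_j\in\{W\}\cup\cX$, associate the operator
\begin{equation}\label{eq:word}
\widehat w=\sum_{j=0}^k\ell_{X_1}\cdots\ell_{X_j}\ell_{X_{j+1}}^*\cdots\ell_{X_k}^*+\sum_{j:\,X_j=W}\ell_{X_1}\cdots\ell_{X_{j-1}}\Lambda\,\ell_{X_{j+1}}^*\cdots\ell_{X_k}^*,
\end{equation}
and extend linearly. Thus $\widehat A1=A$. Multiplying out with \eqref{eq:relations} gives, for $X\in\{W\}\cup\cX$,
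\begin{equation}\label{eq:product}
\widehat X\widehat w=(X\circ w)^\wedge+\ip X{X_1}(X_2\circ\dots\circ X_k)^\wedge+\one\{X=X_1=W\}\,\widehat w .
\end{equation}
So every $\widehat A$ is a polynomial in the operators $\widehat X$, and $AA':=\widehat AA'$ is an associative product. If the words of $A$ have length at most $k$, then
\begin{equation}\label{eq:haagerup}
\|\widehat A\|\le C(k+1)^{3/2}|A| .
\end{equation}
To see this, expand $A$ in orthonormal words and group the terms of \eqref{eq:word} by length, by $j$, and by the presence of $\Lambda$. Products of the $\ell_X$ along orthonormal words of a fixed length are isometries with orthogonal ranges. Each group is therefore bounded by the $\ell^2$ norm of its coefficients, and Cauchy--Schwarz finishes the proof. Both \eqref{eq:product} and \eqref{eq:haagerup} use only \eqref{eq:relations}.

We realize $A\in\cM$ as a random tensor $[A]$ by the rules $[1]=1$ and
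\[
[W]=\sum_i\wick{x_i^{\otimes4}},\qquad[X_1\circ\dots\circ X_k]=\wick{[X_1]P_0[X_2]\cdots P_0[X_k]},\qquad[RB]=(3\Pi-1)[B].
\]
Colons denote the Wick product, that is, the projection onto the top Gaussian chaos. The tensor $[RB]$ is the sum of the two other flattenings of $[B]$. Consequently
\begin{equation}\label{eq:sym}
[W]\text{ and }[B+RB]\text{ are symmetric tensors},\qquad\Pi[\tfrac12RB-B]=0 .
\end{equation}

\begin{lemma}[Realization]\label{lem:real}
Let $A\in\cM$ have bounded norm, size at most $(\log\log d)^2$, and words of length at most $k$. Then on $E_0$, for polylogarithmic $M$,
\[
\|[A]\|_M\le C(k+1)^{3/2}|A|+d^{-1/2+o(1)} .
\]
For fixed $A,A'$, the compressions to $E_0$ satisfy $[A][A']\equiv[AA']$ and $[W]\equiv GG^\T-\beta$. Moreover $2d^{-2}\,\E\ip{[A]}{[A']}\to\ip A{A'}$, and $\|[A]\|_M\le d^{o(1)}$ on $E$.
\end{lemma}

This lemma is proved in Section~\ref{sec:real}.

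\subsection{Solving the problem in the algebra}

We now work in the completion of $\cM$. The projection onto $L^\perp$ is modelled by
\[
\pi=(1-\beta)\sum_{j\ge0}(-1)^jW^{\circ j},\qquad|\pi|^2=1-\beta .
\]
By \eqref{eq:product}, $(W^{\circ j})^\wedge$ is a polynomial in $\widehat W$ whose value at $-\beta$ is $(-\beta)^j$. If $A$ is $1$ or begins with a letter of $\cX$, it follows that
\begin{equation}\label{eq:pi}
\widehat\pi A=\pi\circ A,\qquad(\widehat W+\beta)(\pi\circ A)=0,\qquad\widehat\pi(\pi\circ A)=\pi\circ A .
\end{equation}

Let $U_k$ be the orthonormal polynomials of $\sigma$, so that $\sigma U_k=U_{k+1}+U_{k-1}$. For a polynomial $h=\sum h_kU_k$ and $X$ in the completion of $\cX$, define $F$ and $B=B(X)$ by
\begin{equation}\label{eq:F}
F=\sum_kh_k(1-\beta)^{(1-k)/2}\,\pi\circ(X\circ\pi)^{\circ k}=\mu(1-W)+\theta_hX+B .
\end{equation}
Here $\mu=(1-\beta)^{3/2}h_0$ and $\theta_h=(1-\beta)^2h_1$, and $B$ collects the words of length at least two. If $|X|=1$, then by \eqref{eq:product} and \eqref{eq:pi} the vectors $(1-\beta)^{-k/2}\pi\circ(X\circ\pi)^{\circ k}$ obey the recurrence of the $U_k$ under the operator $\widehat\pi\widehat X\widehat\pi/\sqrt{1-\beta}$. Hence
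\begin{equation}\label{eq:Fh}
F=\sqrt{1-\beta}\;\pi\,h\Big(\frac{\pi X\pi}{\sqrt{1-\beta}}\Big)\,\pi,\qquad(W+\beta)F=0 .
\end{equation}
Write $A_{\le J}$ for the part of $A$ of size at most $J$.

\begin{lemma}[Fixed point]\label{lem:fixed}
Suppose $\theta(\beta)\ne2/3$. There are a polynomial $h$, a number $\eta>0$, and $X$ with $|X|=1$, such that $|X-X_{\le J}|+|F-F_{\le J}|\le Ce^{-cJ}$ for all $J$, and:
\begin{itemize}
\item[(i)] if $\theta(\beta)>2/3$, then $\theta_hX=RB$ and $h\ge\eta$ on $\R$;
\item[(ii)] if $\theta(\beta)<2/3$, then $(1-\theta_h)X=\frac12RB$ and $h(s)\ge s+(1-\beta^2)h_0+\eta$ on $\R$.
\end{itemize}
\end{lemma}

This lemma is proved in Section~\ref{sec:fixed}. Replace $\pi$ and $X$ in \eqref{eq:Fh} by $\pi_{\le J}$ and $X_{\le J}$. By \eqref{eq:haagerup}, the result is within $Ce^{-cJ}$ of $F_{\le J}$, and its words have length $O(J)$. Lemma~\ref{lem:real} and \eqref{eq:fact} thus give, for fixed $J$ and with high probability,
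\begin{equation}\label{eq:finiteF}
\Big\|[F_{\le J}]-\sqrt{1-\beta}\;\Phi\,h\Big(\frac{\Phi[X_{\le J}]\Phi}{\sqrt{1-\beta}}\Big)\Phi\Big\|_\op\le Ce^{-cJ}+o(1).
\end{equation}
All the matrices here are compressed to $E_0$. The matrix $\Phi$ is a polynomial in $GG^\T$ with constant term $1-\beta^{J+1}$. The norms of $G$ and of $[X_{\le J}]$ are bounded independently of $J$.

\begin{proof}[Proof of Proposition~\ref{prop:main}(ii)]
Take
\[
Y=\big[(\tfrac12RB-B)_{\le J}\big]=\big[\mu(1-W)+X_{\le J}-F_{\le J}\big].
\]
Then $\Pi Y=0$ by \eqref{eq:sym}, and $\|Y\|_\op\le d^{o(1)}$. For a unit vector $\xi\in E_0$ we have $\Phi\xi=(1-\beta^{J+1})\xi+O_J(\|G^\T\xi\|)$. The lower bound on $h$ and \eqref{eq:finiteF} give
\[
\ip\xi{[F_{\le J}]\xi}\ge\ip\xi{[X_{\le J}]\xi}+\mu(1+\beta)+\eta\sqrt{1-\beta}-Ce^{-cJ}-C_J\|G^\T\xi\|-o(1).
\]
Also $[1-W]\equiv1+\beta-GG^\T$. For large $J$ we obtain $\ip\xi{Y\xi}\le-c+C_J\|G^\T\xi\|$, which implies the claim.
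\end{proof}

\subsection{Solving the linear equations exactly}

Assume now that $\theta(\beta)>2/3$, so that $\mu>0$. By Lemma~\ref{lem:fixed}(i),
\[
\psi_0:=F_{\le J}/\mu-1=-W+(B+RB)_{\le J}/\mu,
\]
and $[\psi_0]$ is a symmetric tensor. By \eqref{eq:finiteF}, for all large $J$ and with high probability,
\begin{equation}\label{eq:margin}
1+[\psi_0]\succeq c_0>0\quad\text{on }L^\perp\cap E_0,
\end{equation}
with $c_0$ independent of $J$. This tensor satisfies the linear equations only approximately, so we correct it.

On the range of $\Theta$ define $\cA T=(Tg_i)_{i\le n}\in E_0^n$. Its adjoint is $\cA^*q=\Theta\sum_ig_i\otimes q_i$. Let $\cK q$ be the antisymmetric part of the matrix $(\ip{g_i}{q_j})_{i,j}$. We have $\cK\cA=0$, which accounts for the rank deficiency of the system. Put $H=\cA\cA^*+\cK^*\cK$.

\begin{lemma}[Spectral gap]\label{lem:gap}
There are $\kappa>0$ and $\rho<1$ such that, for large $d$ and $M\le d^{1/5}$, we have $\|1-\kappa H\|_M\le\rho$ and $\|\cA^*\|_M\le2$.
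\end{lemma}

This lemma is proved in Section~\ref{sec:gap}. Starting from $T_0=\Theta[\psi_0]$, we run the iteration
\[
r_t=\cA T_t+(g_i)_{i\le n},\qquad\Delta_t=-\kappa\cA^*r_t,\qquad T_{t+1}=T_t+\Delta_t .
\]
Since $\cK r_t=0$, we have $r_{t+1}=(1-\kappa H)r_t$. The corresponding iteration in $\cM$ is
\[
\psi_{t+1}=\psi_t-\kappa\,\Pi^\circ\big((W+\beta)(1+\psi_t)\big).
\]
Here $\Pi^\circ$ kills $1$ and the elements that change sign under reversal, fixes $W$, and maps $B'\in\cB$ and $RB'$ to $\frac13(B'+RB')$ and $\frac23(B'+RB')$ respectively. Thus $[\Pi^\circ A]=\Pi[A]$ whenever $A$ has no constant term.

\begin{lemma}[The first iterations]\label{lem:head}
Fix $J$. For $t=O(\log\log d)$ we have $T_t\equiv[\psi_t]+Z_t$ on $E_0$, where $Z_t$ is a matrix with range in $L$ and entries of degree $O(t+1)$. For fixed $t$ and $M$, we have $\|T_t\|_M=O(1)$ and $\E\|T_t-[\psi_t]\|_F^2=o(d^2)$.
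\end{lemma}

\begin{lemma}[The later iterations]\label{lem:tail}
Fix $J$. With high probability, $\|\Delta_t\|_\op\le(\log d)^{C_J}\rho^t$ for all $1\le t\le\log^2d$.
\end{lemma}

These lemmas are proved in Sections~\ref{sec:head} and~\ref{sec:tail}.

\subsection{Ending the proof}

We prove Proposition~\ref{prop:main}(i). By Lemmas~\ref{lem:real} and~\ref{lem:head} and by \eqref{eq:Fh},
\[
2d^{-2}\,\E\|r_0\|^2\longrightarrow\ip{1+\psi_0}{(W+\beta)(1+\psi_0)}\le Ce^{-2cJ}.
\]
Lemma~\ref{lem:gap} gives $\E\|\Delta_t\|_F^2\le C\rho^{2t}\E\|r_0\|^2$ for fixed $t$. Letting $d\to\infty$, we find
\[
|\psi_{t+1}-\psi_t|\le C\rho^te^{-cJ},
\]
with constants independent of $J$ and $t$. This element has size at most $J+t+1$. Take $t_1=\lceil K\log\log d\rceil$. By Lemma~\ref{lem:real} and \eqref{eq:fact}, with high probability on $E_0$,
\[
\|[\psi_{t_1}-\psi_0]\|_\op\le Ce^{-cJ}\sum_{t\ge0}(J+t+2)^{3/2}\rho^t+o(1).
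\]
Fix $J$ so that this is less than $c_0/2$. Then fix $K$ so that Lemma~\ref{lem:tail} gives $\sum_{t_1\le t\le\log^2d}\|\Delta_t\|_\op=o(1)$.

By Lemma~\ref{lem:gap} and \eqref{eq:fact}, with high probability $\|1-\kappa H\|_\op\le(1+\rho)/2$, $\|\cA^*\|_\op\le3$ and $\|r_0\|\le d^2$. So the increments with $t>\log^2d$ also sum to $o(1)$, and $T_t$ converges to a tensor $T=\Theta T$ with $(1+T)G=0$. The matrix $Z_{t_1}$ does not contribute to quadratic forms on $L^\perp$. Hence \eqref{eq:margin} and Lemma~\ref{lem:head} give $1+T\succeq c_0/2-o(1)$ on $L^\perp\cap E_0$. Since the symmetric matrix $1+T$ vanishes on $L$, it is positive semidefinite on $E_0$. \qed

\section{Auxiliary proofs}

\subsection{Networks and the cut bound}

Write $\sqrt d\,x_{ia}=\an_{ia}+\an_{ia}^*$, where $\an_{ia}$ and $\an_{ia}^*$ are the annihilation and creation operators on $\cF$. A Wick product expands into normally ordered monomials, in which all creation operators stand on the left. Consider a normally ordered operator with $k$ factors. Its \emph{kernel} is its coefficient array, read as a matrix whose rows carry the output index and the indices of the creation operators. The standard bound is
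\begin{equation}\label{eq:kernel}
\|\text{operator}\|_M\le(M+k)^{k/2}\,\|\text{kernel}\|_\op .
\end{equation}
It holds because $\xi\mapsto(\an_{j_1}\cdots\an_{j_r}\xi)_{j_1,\dots,j_r}$ has norm at most $M^{r/2}$ in degree at most $M$.

A \emph{network} $D$ consists of vertices, each with a positive even number of half-edges, of the four legs, and of a perfect matching of all half-edges and legs into \emph{edges}. An edge between two legs is \emph{bare}. The tensor of $D$ is obtained as follows. Give each vertex $v$ a label $i(v)\in[n]$ and each edge $e$ a label $a(e)\in[d]$, as prescribed at the legs. Then sum, over all such labellings, the Wick product of the $x_{i(v),a(e)}$ over the half-edges. With $\nu(D)=\sum_v(1-\deg v/4)$, a \emph{term of order $\gamma$} is a multiple of $d^{-\gamma-\nu(D)}D$.

All our networks have $O((\log\log d)^2)$ half-edges, except in Section~\ref{sec:tail}. The sums of absolute coefficients, the numbers of colourings and contractions, and the prefactor in \eqref{eq:kernel} for polylogarithmic $M$ are then all $d^{o(1)}$. We suppress such factors.

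Colour each half-edge and each leg $+$ or $-$, and take the $+$ slots as rows of the kernel. Let $\mathrm{cut}$ be the number of bicoloured edges plus twice the number of bicoloured vertices. Then
\begin{equation}\label{eq:cut}
\text{the kernel of a term of order $\gamma$ has norm at most }d^{\,1-\gamma-\mathrm{cut}/2}.
\end{equation}
Indeed, with $k$ half-edges, the kernel of $D$ is $d^{-k/2}$ times a tensor product over its vertices and its $(k+4)/2$ edges. A monochromatic vertex contributes $\sqrt n\le d$, a monochromatic edge contributes $\sqrt d$, and every other factor has norm one.

Colouring everything $+$ shows that a term of order $\gamma$ has $L^2$ Frobenius norm $O(d^{1-\gamma})$. The normally ordered parts of the matrix $D$ correspond to the \emph{standard} colourings, in which legs $1,2$ are $+$ and legs $3,4$ are $-$. By parity, these have $\mathrm{cut}\ge2$ unless $D$ is \emph{split}, meaning that no path joins $\{1,2\}$ to $\{3,4\}$.

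For a set $\Omega$ of vertices, let $\partial\Omega$ count the edges with exactly one end in $\Omega$, including edges to legs. A network is \emph{good} if it has a vertex, all degrees are four, and $\partial\Omega\ge4$ for every nonempty $\Omega$. It then has no loop and no bare edge. It is \emph{reducible} if its vertices split into two sets joined by exactly two edges, with legs $1,2$ attached to one set and legs $3,4$ to the other. Concatenations of good networks are good and reducible.

\begin{lemma}\label{lem:good}
Let $D$ be good.
\begin{itemize}
\item[(a)] $D$ is not reducible for two different pairings of its legs.
\item[(b)] If all legs are $+$ and some half-edge is $-$, then $\mathrm{cut}\ge3$.
\item[(c)] If $D$ is irreducible with at least two vertices, then a standard colouring that uses both colours on half-edges has $\mathrm{cut}\ge3$.
\end{itemize}
\end{lemma}

\begin{proof}
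Two splittings as in (a) would cut the vertices into four sets, each carrying one leg and so sending at least three edges to the others. This makes six edges, but the two splittings cut at most four.

For (b) and (c), suppose $\mathrm{cut}\le2$, and let $\Omega_\pm$ be the sets of monochromatic vertices. Either no vertex is bicoloured, or exactly one vertex $v$ and no edge is bicoloured. In (b), the set $\Omega_-$ is then nonempty with $\partial\Omega_-\le3$, a contradiction. In (c), the first alternative and $\partial\Omega_\pm\ge4$ force $(\Omega_+,\Omega_-)$ to be a reducing splitting. In the second alternative $v$ has at least two half-edges of each colour, by $\partial\Omega_\pm\ge4$ or, if $\Omega_\pm$ is empty, because two legs of that colour end at $v$. So it has exactly two, and whichever of $\Omega_\pm$ is nonempty is one side of a reducing splitting.
\end{proof}

We also need the creation parts of $G$ and $G^\T$. Put
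\[
S=\frac1d\sum_iP_0(\an_i^*\otimes\an_i^*)\,e_i^\T,\qquad V=\frac1{d\sqrt\beta}\sum_ie_i\,\big(P_0(\an_i^*\otimes\an_i^*)\big)^\T .
\]
Up to errors $O(M^2/\sqrt d)$ in $\|\cdot\|_M$,
\begin{equation}\label{eq:SV}
G=S+\sqrt\beta\,V^*,\qquad S^*S=1,\qquad V^*V=1 .
\end{equation}
Indeed, the remaining part of $G$ has one creation and one annihilation operator, and its kernel has norm $O(d^{-1/2})$. When $S^*S$ and $V^*V$ are normally ordered, the double contractions give $1+O(1/d)$, and all other kernels have norm $O(1/d)$.

\subsection{Proof of Lemma~\ref{lem:real}}\label{sec:real}

Expand each $P_0$ inside $[A]$. The nonconstant part of $[A]$ becomes a combination of good networks and of \emph{trace terms}, in which every choice of $\Id\Id^\T/d$ rewires two edges and adds one to the order. By \eqref{eq:cut}, $\|[A]\|_M\le d^{o(1)}$ on $E$.

For $X\in\cX$, the good networks of $[X]$ are irreducible by Lemma~\ref{lem:good}(a). Rewiring two edges cannot make them split, by Lemma~\ref{lem:good}(c). So the trace terms of a letter are negligible, and we drop them. In this proof $\ell_X$ denotes the pure creation part of $[X]$ on $E_0$, and $\Lambda=SS^*$. Note that $\ell_W=\sqrt\beta\,SV$. Lemma~\ref{lem:good}(c), and inspection of the single vertex, give
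\[
[X]\equiv\ell_X+\ell_X^*\quad(X\in\cX),\qquad[W]\equiv\ell_W+\ell_W^*+\Lambda\equiv GG^\T-\beta .
\]
It suffices to show that \eqref{eq:word} and \eqref{eq:relations} hold for these operators modulo negligible ones, since \eqref{eq:product} and \eqref{eq:haagerup} then follow by the same computations.

\head{Words}
For each colouring, the kernel of a word is the composition of the kernels of its letters, tensored with identities. It is therefore negligible unless each letter is of type $\ell$, $\ell^*$ or $\Lambda$. Two consecutive letters of types $(\ell^*,\ell)$, $(\ell^*,\Lambda)$, $(\Lambda,\ell)$ or $(\Lambda,\Lambda)$ have $\mathrm{cut}\ge4$, for either summand of the $P_0$ between them. What remains is exactly \eqref{eq:word}.

\head{Relations}
Let $X,X'\in\cX$, with kernels $K,K'$, and normally order $\ell_X^*\ell_{X'}$. Each term contracts legs $1,2$ and some half-edges of $K$ with those of $K'$. Call the other half-edges free.

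Suppose both kernels have free half-edges. The resulting kernel is a composition of flattenings of $K$ and $K'$, each with the free half-edges on one side and everything else on the other. It is negligible by Lemma~\ref{lem:good}(b).

Suppose only $K'$ has free half-edges. The resulting kernel is an $O(d)$-equivariant map on the irreducible module $E_0$. Its operator norm is therefore its Frobenius norm divided by $\sqrt{\dim E_0}$. That Frobenius norm is at most $\|K\|_F\le d$ times the norm of the flattening of $K'$ that separates the contracted slots from the others. The latter is at most $d^{-1/2}$ by Lemma~\ref{lem:good}(c). So this term is negligible, as is the one with the roles exchanged.

The same two arguments apply with $S$ in place of $\ell_X$, and give $S^*\ell_{X'}\equiv0$. Together with \eqref{eq:SV}, this proves all the relations that involve $W$ or $\Lambda$.

By equivariance, the full contractions in $\ell_X^*\ell_{X'}$ give a scalar, which is $2d^{-2}\E\ip{[X]}{[X']}$ up to a negligible error. We identify it by induction on the size. For two good networks with $m$ vertices each, a pairing in Wick's formula contributes $n^jd^{\,l-4m}$ to $\E\ip D{D'}$. Here $j\le m$ counts the classes of vertices and $l\le2m+2$ counts the loops. Equality in both holds only for an isomorphism that fixes the legs, so other pairings contribute $O(d)$. By Lemma~\ref{lem:good}(a), different flattenings of words of length at least two are thus asymptotically orthogonal. Hence, up to negligible errors,
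\[
2d^{-2}\,\E\ip{[RB]}{[RB']}=4d^{-2}\,\E\ip{[B]}{[B']}=2\ip B{B'} .
\]
The last equality follows by applying \eqref{eq:word} to constant inputs and using the relations for smaller letters. This proves \eqref{eq:relations}, and also the convergence of inner products. \qed

\subsection{Proof of Lemma~\ref{lem:fixed}}\label{sec:fixed}

By \eqref{eq:F}, $|B(X)|^2=\varphi(|X|^2)$, where
\[
\varphi(y)=(1-\beta)^2\Big(\beta^2h_0^2+\sum_{k\ge1}h_k^2y^k\Big)-\theta_h^2\,y .
\]
Put $\lambda=1/\theta_h$ in case (i) and $\lambda=1/(2-2\theta_h)$ in case (ii). We must solve $X=\lambda RB(X)$.

\head{Choosing $h$}
Consider first $h(s)=(s+\tau)_+$, where $\tau$ is the minimizer in \eqref{eq:theta}. Stationarity reads $\beta^2\tau=(1-\beta^2)\E(\sigma-\tau)_+$. Using the symmetry of $\sigma$, this gives
\[
\tau=(1-\beta^2)h_0,\qquad\theta_h=\theta(\beta)=:\theta .
\]
Since $\sum h_k^2=\E[h(\sigma)(\sigma+\tau)]=h_1+\tau h_0$, we get $\varphi(1)=\theta(1-\theta)$.

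Let $\sigma'$ be an independent copy of $\sigma$, and let $Dh=(h(\sigma)-h(\sigma'))/(\sigma-\sigma')$. The identity $DU_k=\sum_{i+j=k-1}U_i(\sigma)U_j(\sigma')$ gives $\E Dh=h_1$ and $\E(Dh)^2=\sum kh_k^2$. As $0\le Dh\le1$, it follows that $\varphi'(1)\le\theta(1-\theta)$. Now $2\lambda^2\theta(1-\theta)$ equals $2(1-\theta)/\theta$ in case (i) and $\theta/(2-2\theta)$ in case (ii). In both cases it is less than one, so
\begin{equation}\label{eq:slack}
2\lambda^2\varphi(1)<1,\qquad2\lambda^2\varphi'(1)<1 .
\end{equation}

There are polynomials that dominate $(s+\tau)_+$ on $\R$ and approximate it uniformly on $[-2,2]$, with $Dh$ converging in $L^2$. To obtain them, mollify, approximate in $C^1[-3,3]$, and add a small constant and a high even power of $s/2.5$. For close approximations \eqref{eq:slack} persists. Adding a constant $u>0$ to $h$ changes neither $\lambda$ nor $\varphi'$, and increases $\varphi(1)$ continuously to infinity. Choose $u$ so that $2\lambda^2\varphi(1)=1$. As the approximation improves, $u$ tends to a positive limit. The final polynomial satisfies
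\[
h\ge u,\qquad h(s)-s-(1-\beta^2)h_0\ge\beta^2u-o(1),
\]
which are the required lower bounds.

\head{Solving for $X$}
The component of size $s$ of $B(X)$ involves only smaller components of $X$. So the equation has a unique formal solution $X=\sum_sX_s$. Weight the squared norm of size $s$ by $z^s$. The weighted squared norm of $B(X)$ is then $\varphi(y,z)$, where $y$ is that of $X$. This is a polynomial in $y$ with nonnegative coefficients that are continuous in $z<1/\beta$, and $\varphi(y,1)=\varphi(y)$.

Since $2\lambda^2\varphi(1)=1$ and $2\lambda^2\varphi'(1)<1$, there are $\bar y>1$ and $z>1$ with $2\lambda^2\varphi(\bar y,z)<\bar y$. The partial sums $y_s=\sum_{r\le s}z^r|X_r|^2$ satisfy $y_{s+1}\le2\lambda^2\varphi(y_s,z)$, so they stay below $\bar y$. This proves the geometric decay of $X$ and of $F$. Finally, $|X|^2$ is a fixed point of $2\lambda^2\varphi$ in $[0,\bar y]$. By convexity the only such point is $1$. \qed

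\subsection{Proof of Lemma~\ref{lem:gap}}\label{sec:gap}

Let $q\in E_0^n\otimes\cF$ have norm one and degree at most $2d^{1/5}$. All norms below include the expectation. By \eqref{eq:SV}, $G$ has norm at most $1+\sqrt\beta+o(1)$ in these degrees, which bounds $\cA$, $\cA^*$ and $\cK$. We show that
\begin{equation}\label{eq:gap}
\|\cA^*q\|^2+\|\cK q\|^2\ge c .
\end{equation}
The compression of $H$ to these degrees then has its spectrum in $[c,C]$, and the lemma follows.

Let $G$, $S$ and $V$ act on legs $1,2$. Put $y=Gq=\sum_ig_i\otimes q_i$ and $y'=Sq'$, where $q'=S^*y$. Up to $o(1)$, equation \eqref{eq:SV} shows that $y'$ is orthogonal to $y-y'$, and that
\begin{align*}
\|y-y'\|^2&=\beta\big(\|V^*q\|^2-\|S^*V^*q\|^2\big)\le\beta\big(1-\|S^*V^*q\|^2\big),\\
\|y'\|^2&=\|q+\sqrt\beta\,S^*V^*q\|^2=(1-\beta)\big(1-\|S^*V^*q\|^2\big)+\|\sqrt\beta\,q+S^*V^*q\|^2 .
\end{align*}
Hence $\|y-y'\|^2\le\beta\|y\|^2+o(1)$. Also $\|y\|\ge1-\sqrt\beta-o(1)$.

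Fix $\varepsilon>0$ with $2\beta/(1-\varepsilon^2)<1/3$. This is where we use $\beta<1/6$. If $\|\cK q\|>\varepsilon\|y\|$, then \eqref{eq:gap} holds. Otherwise put $Y=y+y^\T$ and $Y'=y'+y'^\T$. Since $\ip y{y^\T}=\E\sum_{i,j}\ip{g_i}{q_j}\ip{g_j}{q_i}\ge-\|\cK q\|^2$, we have $\|Y\|^2\ge2(1-\varepsilon^2)\|y\|^2$. Therefore
\begin{equation}\label{eq:angle1}
\|Y-Y'\|^2\le\Big(\frac{2\beta}{1-\varepsilon^2}+o(1)\Big)\|Y\|^2 .
\end{equation}

Next, $\|\Pi Y'\|^2=\frac13\|Y'\|^2+\frac83\ip{y'}{y'^{(23)}}$, where $(23)$ exchanges legs $2$ and $3$. Omitting the projection $P_0$ in $S$ changes $y'$ by $o(1)$. So, up to $o(1)$,
\[
\ip{y'}{y'^{(23)}}=d^{-2}\sum_{i,j}\sum_{a,b,c,e}\big\langle q'_{i,ce},\ \an_{ia}\an_{ib}\an_{ja}^*\an_{jc}^*\,q'_{j,be}\big\rangle .
\]
Put this in normal order. Contracting only $\an_{ia}$ with $\an_{ja}^*$ gives $d^{-1}\sum_{i,e}\|\sum_b\an_{ib}q'_{i,be}\|^2\ge0$. All other kernels have norm $O(1/d)$. Moreover, the trace of $y'$ over legs $2,3$ is obtained from $q'$ by a kernel of norm $O(d^{-1/2})$, and its traces over legs $1,2$ and over legs $3,4$ vanish. So $\Theta Y'-\Pi Y'=o(1)$ by \eqref{eq:harm}, and
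\begin{equation}\label{eq:angle2}
\|\Theta Y'\|^2\ge\big(\tfrac13-o(1)\big)\|Y'\|^2 .
\end{equation}
By \eqref{eq:angle1} and \eqref{eq:angle2}, the angle between $Y'$ and $\ker\Theta$ exceeds the angle between $Y'$ and $Y$ by a positive constant. Thus $\|\Theta Y\|\ge c\|Y\|$. Since $\Theta Y=2\cA^*q$, this proves \eqref{eq:gap}. \qed

\subsection{Proof of Lemma~\ref{lem:head}}\label{sec:head}

Put $\bar g=\sum_i\wick{x_i\otimes x_i}$. We have $\cA^*r_t=\Theta(GG^\T(1+T_t))$. Expand $\sum_ix_i^{\otimes4}$ in Wick products. Since $T_t$ is traceless and $\Theta$ kills networks with a bare edge,
\[
T_{t+1}=T_t-\kappa\,\Theta\Big([W]+[W]T_t+\frac{2n}{d^2}T_t+\frac4d\,\bar g\,T_t\Big),
\]
where $\bar g$ acts on leg $1$. We write $T_t=\Theta([\psi_t]+\cE_t)$, with $\cE_0=0$, and follow each term through one iteration. We expand $\Theta$ by \eqref{eq:harm}, multiply using Wick's formula, symmetrize, and discard networks with a bare edge. Call each resulting operation a \emph{move}, and call the increase of the order its \emph{cost}. One iteration multiplies the sum of absolute coefficients by a polynomial in the number of half-edges, so that sum stays $d^{o(1)}$.

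\head{Costs}
Each trace in \eqref{eq:harm} costs $1$. Multiplication by $[W]$ without contraction creates a vertex on legs $1,2$, at cost $0$. Otherwise $r$ half-edges of the new vertex are contracted with half-edges of $j$ old vertices. These vertices merge with it into one vertex $v_*$, which disappears, leaving a factor $n$, if it has no half-edge left. Each contraction gives a factor $1/d$, and each of the $l$ closed loops gives a factor $d$. Every closed loop passes through the old leg $1$ or $2$, so $l\le\min(2,r)$. Comparing the values of $\nu$, the cost is
\[
j+r/2-l-\one\{v_*\text{ disappears}\}.
\]
The contractions of cost less than $1$ all have $j=1$. They are the following.
\begin{itemize}
\item Cost $0$, with $l=2$ and $r=2$. Legs $1,2$ end at the same vertex, and the network is unchanged.
\item Cost $0$, with $l=2$ and $r=4$. That vertex has degree four and is deleted, with total weight $2n/d^2$.
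\item Cost $1/2$, with $l=2$ and $r=3$. If that vertex has degree four, it is deleted and a vertex of degree two is inserted on a leg.
\item Cost $1/2$, with $l=r=1$. The degree of one vertex increases by two, and no $\partial\Omega$ decreases.
\end{itemize}
The same count applies to multiplication by $\bar g/d$, with $l\le1$ and an additional cost $1/2$. Its moves of cost at most $1$ insert or delete a vertex of degree two on a leg (cost $1/2$), or leave the network unchanged (cost $1$).

\head{Main terms}
Apply the moves of cost $0$ to $[\psi_t]$. Also create a vertex on the term of \eqref{eq:harm} in which $\delta$ joins legs $1,2$; this supplies the factor $P_0$ in $[W\circ\psi_t]$. Legs $1,2$ end at a common vertex exactly in the words that begin with $W$. So these moves reproduce the three terms of \eqref{eq:product} and yield $[\psi_{t+1}]$, up to terms of order at least $2$. Everything else goes into $\cE_{t+1}$.

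All terms of $\cE_t$ have order at least $1/2$, which proves the Frobenius estimate. By \eqref{eq:cut}, they are negligible unless they are split and have order at most $1$. A term of $\cE_t$ of order at most $1$ arises from a good network by moves of cost $0$, together with either one move of cost $1/2$ or $1$, or two moves of cost $1/2$. In this process no vertex is created on a bare edge joining legs $1,2$.

\head{Weak sets}
Call a nonempty vertex set \emph{weak} if $\partial\Omega\le2$. Let $w(D)$ be the largest number of disjoint weak sets. A split network without bare edges has $w\ge2$. Moves of cost $0$ do not increase $w$. Indeed, deletion preserves the boundaries of the remaining sets, and removing a newly created vertex from a weak set leaves a weak set.

A move of cost at most $1$ on a good network gives $w\le1$. For a trace, every weak set contains both ends of the new edge. For $\bar g/d$ the claim is clear. For a contraction with $[W]$, a weak set must contain $v_*$ or both ends of a \emph{shortcut}, by which we mean a new edge between two old vertices other than $v_*$. A shortcut passes through the old leg $1$ or $2$. Cost at most $1$ forces $l\ge1$, so there is at most one shortcut. It can coexist with $v_*$ only if $j=l=1$ and $r=2$. In that case a set containing $v_*$ and neither end of the shortcut has lost two boundary edges and gained the two new legs, so it is not weak. This proves the claim.

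Now consider two moves of cost $1/2$; such moves create no shortcut. After the first one, the network either has no weak set, or is a good network with one vertex $v$ of degree two inserted in an edge. In the latter case $\{v\}$ is the only weak set. Moves of cost $0$ preserve each description. The second move therefore leaves $w\le1$, unless it inserts a second vertex of degree two.

In that remaining case, let $u_j$ be the two-legged network obtained from $\bar g$ by creating $j$ successive vertices on its two legs. The network is a good network, or a pair of bare edges, with some $u_j$ and $u_k$ inserted in its edges. Moves of cost $0$ preserve this description. We conclude that the only split terms of $\cE_t$ of order at most $1$ are multiples of $d^{-2}\wick{u_ju_k^\T}$, and these have order exactly $1$.

\head{The exceptional terms}
Put $\tilde u_j=P_0u_j/d$. By the cut bound, only the creation part of $\tilde u_j$ is not negligible. Thus, with the operators of Section~\ref{sec:real},
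\[
\tilde u_j\equiv\ell_W^{\,j}\,S\one_n/d,\qquad d^{-2}\wick{u_ju_k^\T}\equiv\tilde u_j\tilde u_k^\T\quad\text{on }E_0 .
\]
The kernel of $V^*\one_n/d$ has norm $O(1/d)$. Hence \eqref{eq:relations} gives
\[
\tilde u_{j+1}\equiv(GG^\T-\beta-1)\tilde u_j-\beta\tilde u_{j-1},\qquad\tilde u_{-1}=0 .
\]
Since $\tilde u_0=G\one_n/d\in L$, each $\tilde u_j$ agrees with a polynomial vector in $L$ up to a negligible error. Substituting these vectors defines $Z_t$.

Finally, the corrections in the outer $\Theta$ either vanish on $E_0$, or have order at least $1$ and are not split, or have order at least $2$. So they are negligible, and $T_t\equiv[\psi_t]+Z_t$. Every split term that occurred has order at least $1$. Hence \eqref{eq:kernel} and \eqref{eq:cut} give $\|T_t\|_M=O(1)$ for fixed $t$ and $M$. \qed

\subsection{Proof of Lemma~\ref{lem:tail}}\label{sec:tail}

Constants in this proof may depend on $J$. Restrict $d$ to one residue class modulo the denominator of $\alpha$, so that $n-\alpha d^2$ is constant. Fix integers $t,p\ge1$ and regard the dimension as a variable. By Wick's formula and \eqref{eq:harm},
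\[
f(1/d)=d^{-2}\Big(\Big(1+\frac2d\Big)\Big(1+\frac4d\Big)\Big)^{2p(t+2)}\,\E\operatorname{tr}\Delta_t^{2p}
\]
defines a Laurent polynomial $f$ of degree at most $m=Cpt$, where $\operatorname{tr}$ is the matrix trace on $E$. By Lemma~\ref{lem:head}, $f(1/d)$ stays bounded as $d\to\infty$. So $f$ is a polynomial.

Put $d_0=(Cm)^5$ with $C$ large, and consider dimensions $d'\in[d_0,d_0^2]$ in the residue class. We have $\Delta_t=-\kappa\cA^*(1-\kappa H)^tr_0$. Apply Lemma~\ref{lem:gap} to one tensor factor of $r_0^{\otimes p}$ at a time; all degrees stay below $d_0^{1/5}$. This gives, in dimension $d'$,
\[
\E\operatorname{tr}\Delta_t^{2p}\le\E\|\Delta_t^{\otimes p}\|_F^2\le(C\rho^t)^{2p}\,\E\|r_0\|^{2p}\le(d_0^C\rho^t)^{2p}.
\]
The last step uses Gaussian hypercontractivity for $r_0$, whose degree is fixed. Hence $|f(1/d')|\le(d_0^C\rho^t)^{2p}$.

Every point of $[0,1/d_0]$ is within $C/d_0^2$ of one of the points $1/d'$. Markov's inequality for polynomials gives $\sup|f'|\le2m^2d_0\sup|f|$ on this interval. Since $d_0\ge Cm^2$, it follows that $\sup|f|\le2(d_0^C\rho^t)^{2p}$. Therefore, for every $d\ge d_0$ in the class,
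\[
\E\|\Delta_t\|_\op^{2p}\le2d^2\big((Cpt)^C\rho^t\big)^{2p}.
\]
For $p=\lceil\log d\rceil$ and $t\le\log^2d$, the number $d_0$ is polylogarithmic in $d$, so this bound applies. Markov's inequality and a union bound over $t$ complete the proof. \qed

\end{document}
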